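\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\inte}{int}

\title{Inscribed polyhedra and the Lebesgue area of continuous surfaces}
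\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The areas of polyhedra inscribed in a surface need not converge to the area of the surface. Ge\"ocze's problem asks whether their lower limit is nevertheless always the Lebesgue area. We show that it is, for every continuous map of a square into $\R^d$. No reparametrization is needed: the polyhedra are Lagrange interpolants of the given map on rectilinear triangulations of arbitrarily small mesh size. These triangulations cannot be fixed in advance. We obtain them from a blow-up and covering argument in conformal coordinates, followed by a straightening of the cell boundaries. The case of graphs $z=u(x,y)$ is due to Mambriani and Mulholland.

\vspace{4pt}
\noindent\textsc{MSC (2020):} 28A75 (primary); 26B15, 41A05.

\noindent\textsc{Keywords:} Lebesgue area, Ge\"ocze problem, inscribed polyhedron, Lagrange interpolation, piecewise affine, blow-up.
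\end{abstract}

\maketitle

\section{Introduction}

The length of a continuous curve is the limit of the lengths of inscribed polygons. For surfaces the corresponding statement fails: as Schwarz observed, polyhedra inscribed in a cylinder can converge to it while their areas tend to infinity. Lebesgue~\cite{Leb} therefore defined area as the lower limit of the areas of \emph{all} approximating polyhedra, inscribed or not, and the classical theory of surface area~\cite{Rado48,Ces} rests on this definition. Whether one obtains the same number from inscribed polyhedra alone is known as \emph{Ge\"ocze's problem}, see~\cite{Rado43,Rado48}. Here we solve it for all continuous surfaces of the type of the disc.

Let $Q=[0,1]^2$. A \textbf{triangulation} $\T$ of $Q$ is always finite, conforming and made of straight triangles, and $\mesh\T$ is the length of its longest edge. If $p\colon Q\to\R^d$ is affine on each triangle of some triangulation, then $\Area(p)$ is the sum of the areas of the image triangles. The \textbf{Lebesgue area} of a continuous map $f\colon Q\to\R^d$ is
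\[
  L(f):=\inf\Bigl\{\,\liminf_{j\to\infty}\Area(p_j)\ :\ p_j\text{ piecewise affine},\ p_j\to f\text{ uniformly}\,\Bigr\}.
\]
The polyhedron \textbf{inscribed} in $f$ over $\T$ is the Lagrange interpolant $I_\T f$, which is affine on each triangle and equals $f$ at the vertices. Our main result is the following.

\begin{theorem}\label{thm:main}
For every continuous map $f\colon Q\to\R^d$ there are triangulations $\T_j$ of $Q$ such that, as $j\to\infty$,
\begin{itemize}
\item[(i)] $\mesh\T_j\to0$, and hence $I_{\T_j}f\to f$ uniformly;
\item[(ii)] $\Area(I_{\T_j}f)\to L(f)$.
\end{itemize}
In other words, $L(f)=\liminf_{\mesh\T\to0}\Area(I_\T f)$.
\end{theorem}

In the classical formulation a polyhedron counts as inscribed if it interpolates \emph{some} parametrization of the surface, which amounts to allowing curvilinear triangles in $Q$. Theorem~\ref{thm:main} gives more, since it holds in \emph{every} parametrization. We claim no lower bound on the angles of the triangles, and the proof is specific to two-dimensional parameter domains.

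For graphs $f(x)=(x,u(x))$ with $u$ real-valued, partial results of Rad\'o~\cite{Rado43} and Huskey~\cite{Hus} were followed by the solutions of Mambriani~\cite{Mam} and Mulholland~\cite{Mul}. Parametric surfaces can be treated when they have enough regularity. Sobolev maps are norm limits of suitable interpolants (see Van Schaftingen~\cite{VS}), and by Morrey's representation theorem~\cite{Mor} non-degenerate surfaces of finite area have a $\mathrm W^{1,2}$-parametrization. A general surface of finite area has no such parametrization, as is shown by $f(x)=c(x_1)$ for a curve $c$ without rectifiable subarcs. To our knowledge the general problem has remained open, even in the curvilinear formulation. The recent polyhedral approximations of metric surfaces~\cite{NR} are intrinsic and do not yield inscribed polyhedra.

Our strategy comes from the work of Kristensen and Rindler~\cite{KR} on area-strict piecewise affine approximation of BV functions. They blow up at almost every point, use a covering theorem to select cells adapted to the blow-ups, and build the mesh on these cells, so that a crude estimate is needed only on a set of small measure. Their approximations are not interpolants, and their blow-ups use the derivative of the function, which we do not have. We blow up the conformal factors of a minimizing sequence instead, and our cells are discs. The use of conformal coordinates on approximating surfaces goes back to McShane and Morrey~\cite{Mor}, and their degeneration is handled by a tree of rescalings as in~\cite{Par}.

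Discs are the right cells because of the next result, which holds for every map and has the sharp isoperimetric constant. The terminology is explained in Section~\ref{sec:graphs}.

\begin{theorem}\label{thm:graph}
Let $\Gamma$ be a rectilinear plane graph with $\partial Q\subset\Gamma\subset Q$. Assume that its edges have length at most $r$ and that every point of $Q$ is within distance $R$ of $\Gamma$. Then $\Gamma$ can be completed, without new vertices, to a triangulation $\T$ of $Q$ with
\[
  \mesh\T\le\sqrt{r^2+4R^2}.
\]
For every $f\colon Q\to\R^d$ and every simply connected face $A\subset Q$ of $\Gamma$,
\[
  \Area(I_\T f|_A)\le\frac{\per(A)^2}{4\pi},
\]
where $\per(A)$ is the length of the closed polygon in $\R^d$ inscribed in $f$ along $\partial A$.
\end{theorem}

The main difficulty in applying this theorem is that the boundaries of our cells are curves in $Q$ over which we have no control as we move along the minimizing sequence. They may wind arbitrarily often and come arbitrarily close to each other. Lemma~\ref{lem:straight} replaces them simultaneously by polygons without increasing their image lengths by more than a prescribed error.

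We close the introduction by showing that the triangulations in Theorem~\ref{thm:main} have to depend on $f$.

\begin{proposition}\label{prop:fixed}
For every sequence of triangulations $\T_j$ with $\mesh\T_j\to0$ there is a continuous map $f\colon Q\to\R^2$ with $L(f)=0$ and $\limsup_j\Area(I_{\T_j}f)=\infty$.
\end{proposition}

\begin{proof}
Choose a linear function $l\colon Q\to\R$ that is injective on the countable set of all vertices. For $c\in\mathrm C(l(Q);\R^2)$ we have $L(c\circ l)=0$, as we see by approximating $c$ with polygons. The sets
\[
  F_M:=\{\,c:\ \Area(I_{\T_j}(c\circ l))\le M\text{ for all }j\,\}
\]
are closed, and by Baire's theorem it suffices to show that they have empty interior.

Given $c$, $j$ and $\eps>0$, add to $c$ a piecewise affine curve of norm at most $2\eps$ which takes the value $\eps(a_v,b_v)$ at $l(v)$ for each vertex $v$ of $\T_j$. Here the $a_v,b_v$ are independent symmetric random signs. If $\Delta$ is twice the signed area of the image of a triangle $uvw$, then $\mathbb E|\Delta|\ge|\mathbb E(\Delta a_vb_w)|=\eps^2$. The expected total area is thus at least $\eps^2\#\T_j/2$, which exceeds $M$ for large $j$.
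\end{proof}

\section{Interpolation on a plane graph and proof of Theorem~\ref{thm:graph}}\label{sec:graphs}

We use elementary facts about plane graphs, for which we refer to~\cite{MT}. A \textbf{plane graph} is a finite union of arcs, the edges, which meet only at their endpoints, the vertices. It is \textbf{rectilinear} if the edges are segments. Its \textbf{faces} are the components of its complement in $\R^2$. A \textbf{hole} of a bounded face is a bounded component of the complement of that face. A bounded face of a graph with $c$ components has at most $c-1$ holes.

\begin{definition}
Let $G$ be a plane graph with non-negative weights on its edges. A \textbf{cell} of $G$ is a bounded face of a connected subgraph of $G$. The \textbf{perimeter} $\per(A)$ of a cell $A$ is the total weight of the edges in $\partial A$, where an edge counts twice if $A$ lies on both of its sides. For a finite family $\A$ of cells we put
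\[
  \|\A\|:=\Bigl(\sum_{A\in\A}\per(A)^2\Bigr)^{1/2}.
\]
\end{definition}

A cell $A$ has no holes and a connected boundary. This boundary is traced by a closed walk of weight $\per(A)$, whose winding number is odd on $A$ and zero outside $\cl A$. When $G$ is rectilinear and a map $f$ is given, the weight of an edge $[a,b]$ is always $|f(a)-f(b)|$. For a polygonal path $\beta=(x_0,\dots,x_m)$ we write
\[
  |\beta|_f:=\sum_{i=1}^m|f(x_i)-f(x_{i-1})|.
\]

The area estimate rests on the fact that a polyhedral disc without interior vertices can be unfolded into the plane.

\begin{lemma}\label{lem:area}
Let $f\colon Q\to\R^d$ and $D:=\diam f(Q)$. Let $A$ be a cell of the edge graph of a triangulation $\T$, and assume that the open set $A$ contains no vertex of $\T$. Then
\begin{equation}\label{eq:iso}
  \Area(I_\T f|_A)\le\frac{\per(A)^2}{4\pi}.
\end{equation}
If the boundary walk of $A$ has weight at most $s$ after at most two of its steps are omitted, then also
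\begin{equation}\label{eq:thin}
  \Area(I_\T f|_A)\le s(s+2D).
\end{equation}
\end{lemma}

\begin{proof}
Every edge of $\T$ inside $A$ is a crosscut of $A$ and so separates it. Hence the triangles in $A$, with adjacency across these edges, form a tree. Proceeding along the tree, place congruent copies of the image triangles in the plane, so that neighbours share their common side and each copy has non-negative signed area. The copies may overlap or be degenerate. The remaining sides form a closed plane polygon of length $\per(A)$, and its signed area $\frac12\oint(x\,\mathrm dy-y\,\mathrm dx)$ equals $\Area(I_\T f|_A)$. The isoperimetric inequality for closed, not necessarily simple, plane curves (see~\cite{Oss}) gives~\eqref{eq:iso}.

If $e_1,\dots,e_m$ are the edge vectors of this polygon, then its signed area is $\frac12\sum_{i<i'}e_i\wedge e_{i'}$. Let $e,e'$ be two of them such that the others have total length at most $s$. Then $|e|,|e'|\le D$ and $|e+e'|\le s$, whence $|e\wedge e'|\le Ds$. The area is therefore at most $\frac12(Ds+2Ds+s^2/2)$, which implies~\eqref{eq:thin}.
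\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We use the constrained Delaunay triangulation~\cite{LL}. By adding segments as long as possible, $\Gamma$ can be completed to a triangulation without new vertices. Among these completions choose $\T$ to minimize $\int_Qh$, where $h$ is the interpolant of $|x|^2$ over $\T$.

The function $h$ is convex across every edge $[a,b]$ of $\T$ that is not in $\Gamma$. Indeed, let $abc$ and $abc'$ be the adjacent triangles. If convexity failed, $c'$ would lie inside the circle through $a,b,c$. The quadrilateral $acbc'$ would then be strictly convex, and replacing $[a,b]$ by $[c,c']$ would decrease $\int_Qh$.

Put $e(x):=h(x)-|x|^2$. On an edge $[a,b]$ of $\T$ the maximum of $e$ is $|a-b|^2/4$. Thus $e\le r^2/4$ on $\Gamma$, and it suffices to show that $\max e\le r^2/4+R^2$. Suppose that the maximum is attained at $x_0\notin\Gamma$, and let $\rho:=\dist(x_0,\Gamma)\le R$. The function $\varphi(x):=e(x)+|x-x_0|^2$ differs from $h$ by an affine function, so it is convex on $B(x_0,\rho)$. Since $\varphi(x)\le\varphi(x_0)+|x-x_0|^2$, its only subgradient at $x_0$ is zero, and hence $\varphi\ge\varphi(x_0)$ on this disc. At a point $z\in\Gamma$ nearest to $x_0$ we obtain
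\[
  e(x_0)\le e(z)+\rho^2\le r^2/4+R^2.
\]
Finally, no face of $\Gamma$ contains a vertex of $\T$, so the area estimate is~\eqref{eq:iso}.
\end{proof}

Our cells will overlap, whereas Theorem~\ref{thm:graph} requires a partition. The next lemma passes from one to the other. Its first part is a planar version of an uncrossing argument from combinatorial optimization, see for example~\cite{ST}.

\begin{lemma}\label{lem:uncross}
Let $G\subset Q$ be a weighted plane graph, $Z$ a subgraph containing $\partial Q$, and $W$ a union of bounded faces of $Z$. Denote by $|Z|$ the total weight of the edges of $Z$ that do not lie in $\partial Q$. Let $\A$ be a finite family of cells whose closures cover $Q\setminus\cl W$, and assume that none of them contains a component of $Z$. Then there is a finite family $\A'$ of cells such that:
\begin{itemize}
\item[(i)] its members are disjoint from each other and from $Z\cup W$, and each lies in a member of $\A$;
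\item[(ii)] their closures cover $Q\setminus\cl W$;
\item[(iii)] $\|\A'\|\le\|\A\|+2|Z|$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that two members $A,B$ of $\A$ intersect. If their boundaries are disjoint, then one contains the other, because the boundaries are connected and cells have no holes. In that case we discard the smaller one.

Otherwise $\partial A\cup\partial B$ is connected, so the components of $A\setminus\cl B$ and of $B\setminus\cl A$ are cells. Let $a$ and $b$ be the respective sums of their perimeters. We claim that
\begin{equation}\label{eq:posi}
  a+b\le\per(A)+\per(B).
\end{equation}
Consider an edge of $\partial A\cup\partial B$, and let $S_A$, $S_B$ be the sets of its sides on which $A$, respectively $B$, lies. The edge is counted $\#(S_A\triangle S_B)$ times on the left of~\eqref{eq:posi}. If it lies in both boundaries, it is counted $\#S_A+\#S_B$ times on the right. If it lies only in $\partial A$, say, it is counted $\#S_A\ge1$ times on the right, while $S_B$ consists of both sides or of none. In each case the count on the left is not larger, which proves~\eqref{eq:posi}.

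By symmetry we may therefore assume $a\le\per(A)$, and we replace $A$ by the components of $A\setminus\cl B$. Neither operation increases $\|\A\|$ or changes the union of the closures. Both decrease the number of faces of $G$ contained in members of $\A$, counted with multiplicity. After finitely many operations the cells are disjoint.

Every component of $Z$ that meets one of these cells $A$ also meets $\partial A$. Hence the components of $A\setminus Z$ are cells. Their perimeters add up to $\per(A)+2z_A$, where $z_A$ is the weight of the edges of $Z$ inside $A$, and $\sum_Az_A\le|Z|$. Let $\A'$ consist of those components that do not lie in $W$. Then (i) and (ii) hold, and (iii) follows from Minkowski's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We begin with the straightening lemma. Given a finite set $X$ in the plane, we call two paths in $\R^2\setminus X$ with the same endpoints \textbf{equivalent} if together they form a closed curve with even winding number about every point of $X$. The essential feature of the lemma is that $\theta$ does not depend on the arcs. For simple polygons inscribed in a single arc, compare~\cite{BG}.

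\begin{lemma}\label{lem:straight}
Let $f\colon Q\to\R^d$ be continuous, $X\subset\inte Q$ finite, $n\in\mathbb N$ and $r,\tau\in(0,1)$. Then there is $\theta>0$ with the following property. Let $p\colon Q\to\R^d$ be continuous with $\|p-f\|_\infty<\theta$, and let $\gamma_i$ be at most $n$ arcs in $Q\setminus X$ that meet $\partial Q$ at most in their endpoints. Then there exist a rectilinear plane graph $G\subset Q\setminus X$ and walks $w_i$ in $G$ such that:
\begin{itemize}
\item[(i)] the edges of $G$ are shorter than $r$, and $G$ meets $\partial Q$ only in endpoints of the $\gamma_i$;
\item[(ii)] $w_i$ has the same endpoints as $\gamma_i$ and is equivalent to it;
\item[(iii)] $|w_i|_f\le\length(p\circ\gamma_i)+\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $k:=\#X$. In this proof $C$ denotes constants that depend only on $n$ and $k$. Let $0<\eta<r$, let $\omega>0$ bound the oscillation of $f$ on sets of diameter at most $\eta$, and put $\theta:=\omega\eta^2$. We shall prove (iii) with $C\omega$ in place of $\tau$. This suffices, since $\omega$ can be made arbitrarily small by the choice of $\eta$.

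Call a polygonal path $(x_0,\dots,x_m)$ in $Q\setminus X$ \emph{admissible} if its edges are shorter than $\eta$ and it meets $\partial Q$ at most in $x_0$ and $x_m$. Declaring one more point of an admissible path $\beta$ to be a vertex increases $|\beta|_f$ by at most $2\omega$.

Finitely many admissible paths are in \emph{general position} if each has an inner vertex, all inner vertices are distinct, and no line through an inner vertex contains two further points that are vertices or belong to $X$. This can be achieved by inserting a vertex next to an endpoint and then moving the inner vertices slightly. The equivalence classes are preserved, and $|\cdot|_f$ and $|\cdot|_p$ change arbitrarily little.

\step{Step 1: Reduction of a path.}
Let $(x_0,\dots,x_m)$ be admissible and in general position. Among the equivalent admissible paths obtained by deleting some of $x_2,\dots,x_{m-2}$, take one with the fewest vertices. We call it the \emph{reduced} path and denote it again by $(x_0,\dots,x_m)$. By the triangle inequality, reduction increases neither $|\cdot|_f$ nor $|\cdot|_p$.

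A \emph{shortcut} is an index interval $[i,i']\subset[1,m-1]$ with $i'\ge i+2$ and $|x_i-x_{i'}|<\eta$. The winding numbers of the closed polygon $(x_i,\dots,x_{i'},x_i)$ about the points of $X$ assign to it a vector in $(\Z/2)^k$. There cannot be $k+1$ non-overlapping shortcuts. For then the vectors of some non-empty subfamily would sum to zero, and taking these shortcuts would give an equivalent path with fewer vertices.

Choose a shortcut with the least right end, then one with the least right end among those that start at or after that index, and so on. This selects at most $k$ right ends. Cutting out the edge just before each of them, as well as the first and the last edge, we split the path into at most $2k+3$ \emph{pieces}. Each piece is a single edge or contains no shortcut.

Every piece is a simple arc. Indeed, consecutive edges are not collinear. If $[x_i,x_{i+1}]$ and $[x_{i'},x_{i'+1}]$ met for some $i'\ge i+2$, then
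\[
  |x_i-x_{i'}|+|x_{i+1}-x_{i'+1}|\le|x_i-x_{i+1}|+|x_{i'}-x_{i'+1}|<2\eta,
\]
and the piece would contain a shortcut. Moreover, the vertices of even index in a piece are at mutual distance at least $\eta$. So a reduced path has at most $C\eta^{-2}$ edges.

\step{Step 2: Almost shortest paths.}
Let $\mu_i$ be the infimum of $|\beta|_f$ over the admissible paths $\beta$ equivalent to $\gamma_i$. A sufficiently fine polygon inscribed in $\gamma_i$ is such a path. After putting it in general position and reducing it, we obtain a path $\beta$ with at most $C\eta^{-2}$ edges and $|\beta|_p\le\length(p\circ\gamma_i)+\omega$. Hence
\begin{equation}\label{eq:mu}
  \mu_i\le|\beta|_p+2\theta\,C\eta^{-2}\le\length(p\circ\gamma_i)+C\omega.
\end{equation}

Now choose reduced paths $\beta_i$ equivalent to $\gamma_i$, jointly in general position, with $|\beta_i|_f<\mu_i+\omega$. List all their pieces as $\alpha_1,\alpha_2,\dots$; there are at most $C$ of them. Any two pieces meet in finitely many points.

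Let $a\ne b$ be points of a piece $\alpha$ of $\beta_i$, and let $\beta$ be an admissible path from $a$ to $b$ that is equivalent to the subarc $\alpha[a,b]$. Replacing this subarc by $\beta$ in $\beta_i$ gives a competitor for $\mu_i$. Since inserting $a$ and $b$ as vertices costs at most $4\omega$, we find
\begin{equation}\label{eq:short}
  |\alpha[a,b]|_f\le|\beta|_f+5\omega.
\end{equation}

\step{Step 3: Construction of the graph.}
We treat the pieces in turn and keep certain subarcs of them, called \emph{strands}. Suppose that $M$ strands have been chosen from $\alpha_1,\dots,\alpha_{t-1}$, and put $\alpha:=\alpha_t$. The finitely many points of $\alpha$ that lie on these strands are called \emph{contacts}.

To each contact assign one strand through it. Two contacts $a,b$ have the same \emph{type} if they are assigned the same strand $\kappa$ and $\alpha[a,b]$ is equivalent to $\kappa[a,b]$. This is an equivalence relation, and there are at most $2^kM$ types.

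Follow $\alpha$ from its initial point to the first contact $a$. Let $b$ be the last contact of the same type, possibly $a$ itself, and travel from $a$ to $b$ along their strand. Then follow $\alpha$ from $b$ to the next contact, and continue in this way to the end of $\alpha$. No type is used twice. So the resulting \emph{route} contains at most $2^kM+1$ non-trivial subarcs of $\alpha$, and these are the new strands. Apart from their endpoints, they are disjoint from each other and from the older strands. The route is equivalent to $\alpha$. By~\eqref{eq:short}, applied to the piece containing $\kappa$, each detour satisfies
\begin{equation}\label{eq:detour}
  |\kappa[a,b]|_f\le|\alpha[a,b]|_f+5\omega.
\end{equation}

When all pieces have been treated, there are at most $C$ strands, and each route consists of at most $C$ subarcs of strands. Let $G$ be the union of the strands. Its vertices are the original vertices on the strands and the at most $C$ endpoints of the subarcs that make up the routes. Then $G$ is a rectilinear plane graph satisfying (i).

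Let $w_i$ be the concatenation of the routes of the pieces of $\beta_i$. It satisfies (ii). Each of the at most $C$ detours costs $5\omega$ by~\eqref{eq:detour}, and each of the at most $C$ passages through a new vertex costs $2\omega$. Thus $|w_i|_f\le|\beta_i|_f+C\omega$, and (iii) follows from~\eqref{eq:mu}.
\end{proof}

We are now in a position to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Interpolants converge uniformly to $f$ as the mesh size tends to zero, so the lower limit of their areas is at least $L:=L(f)$. We may therefore assume that $L<\infty$. Fix $r\in(0,1)$ with $1/r\in\mathbb N$, and $\eps\in(0,1)$. We shall construct a triangulation $\T$ with $\mesh\T\le5r$ and
\begin{equation}\label{eq:goal}
  \Area(I_\T f)\le\frac1{4\pi}\Bigl(\sqrt{4\pi L+C\eps}+8\eps\Bigr)^2+6\eps(6\eps+2D),
\end{equation}
where $D:=\diam f(Q)$. From now on $C$ denotes absolute constants. Letting $r,\eps\to0$ then proves the theorem.

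The points of $Y:=r\Z^2\cap Q$ are called \emph{marked}. We put $k:=\#Y$ and $X:=Y\cap\inte Q$. The mesh will be small because no face of the final graph will contain two points of $X$.

\step{Step 1: Conformal coordinates and blow-up at the marked points.}
Extending and mollifying a minimizing sequence, we find smooth maps $p_j\colon\R^2\to\R^d$ that converge to $f$ uniformly on $Q$ and whose areas over $Q$ tend to $L$. Add to the pull-back of the Euclidean metric under $p_j$ a small positive multiple of $|\mathrm dx|^2$. This gives Riemannian metrics $g_j$ for which $p_j$ does not increase lengths and for which the area of $Q$ still tends to $L$.

Let $\D$ be the open unit disc. By the uniformization theorem and Carath\'eodory's extension theorem for Jordan domains (see~\cite{Pom} for the latter), there are homeomorphisms $\psi_j\colon\cl\D\to Q$ that are smooth in $\D$ and satisfy $\psi_j^*g_j=\lambda_j^2|\mathrm dz|^2$ there, with $\lambda_j>0$. Put $\lambda_j:=0$ outside $\D$. Then $\int\lambda_j^2\to L$, and we may assume $\int\lambda_j^2\le L+1$. For a circle $\Sigma$ let
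\[
  \ell_j(\Sigma):=\int_\Sigma\lambda_j\,\mathrm ds.
\]
This bounds the length of $p_j\circ\psi_j$ on $\Sigma\cap\cl\D$. Until the end of Step~4 we identify $Q$ with $\cl\D$ by means of $\psi_j$, so the positions of the marked points depend on $j$.

We arrange the marked points in a tree, passing to subsequences as needed. Its nodes are subsets $S\subset Y$. Each node other than a leaf has a \emph{frame}, that is, a sequence of coordinates $w=(z-z_j^S)/t_j^S$. The root is $Y$ with the frame $w=z$.

Given a node $S$ with a frame, we may assume that the points of $S$ converge in this frame. Let $P_S\subset\cl\D$ be the set of limits. The points with a common limit form a child $S'$ of $S$. We let $z_j^{S'}$ be the position of a fixed point of $S'$. If $S'$ is a single point, it is a leaf. Otherwise we let $t_j^{S'}$ be its diameter in the coordinate $z$ and repeat the construction.

Every node other than the root and the leaves has at least two children. So the construction stops, and there are at most $2k$ nodes. We have $t_j^{S'}/t_j^S\to0$, and in the frame of $S$ the marked points outside $S$ tend to infinity. Consequently:
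\begin{itemize}
\item[(F)] If for each frame $S$ we take a compact subset of $\R^2\setminus P_S$, then these sets, viewed in the coordinate $z$, are pairwise disjoint for large $j$.
\end{itemize}

In the frame of $S$ the conformal factor is $t_j^S\lambda_j(z_j^S+t_j^Sw)$. This rescaling preserves $\mathrm L^2$-norms and line integrals. We may assume that the rescaled factors converge weakly in $\mathrm L^2(\R^2)$ to some $\lambda^S\ge0$, and that the rescaled discs $\D$ converge to an open disc, an open half-plane or the plane, denoted $\Omega^S$. Then $\lambda^S=0$ almost everywhere outside $\Omega^S$. By (F) and weak lower semicontinuity,
\begin{equation}\label{eq:sum}
  \sum_S\int(\lambda^S)^2\le L.
\end{equation}

\step{Step 2: Necks.}
Choose $\delta\in(0,1/4)$ so small that the points of each $P_S$ are more than $4\delta$ apart and that
\[
  \sigma:=\Bigl(\frac{2\pi(L+1)}{\log(1/\delta)}\Bigr)^{1/2}\le\frac{\eps}{4k}.
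\]
For each child $S'$ of a node $S$ draw an \emph{outer} circle about $z_j^{S'}$ with radius in $[\delta^2t_j^S,\delta t_j^S]$. If $S'$ is not a leaf, also draw a concentric \emph{inner} circle with radius in $[\delta^{-1}t_j^{S'},\delta^{-2}t_j^{S'}]$. For any centre $z$ the Cauchy--Schwarz inequality gives
\[
  \int_0^\infty\ell_j(\partial B(z,\rho))^2\,\frac{\mathrm d\rho}{\rho}\le2\pi(L+1).
\]
So we can choose these circles with $\ell_j\le\sigma$ and not tangent to $\partial\D$.

Their intersections with $\cl\D$ are the \emph{neck curves}. Each is a closed curve in $\D$ or a crosscut of $\D$, and the sum of their lengths $\ell_j$ is at most $\eps$. The \emph{neck} of $S'$ is the open part of $\D$ between its two circles, or inside its only circle if $S'$ is a leaf. For large $j$ the following properties hold by construction.
\begin{itemize}
\item[(N1)] The necks have disjoint closures. The part of $\cl\D$ outside these closures is covered by the compact sets
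\[
  K_S:=\cl{B(0,\delta^{-2})}\setminus\bigcup_{a\in P_S}B(a,\delta^2/2),
\]
each taken in the frame of $S$.
\item[(N2)] A neck $N$ contains at most one point of $X$. Every closed neck curve encloses a point of $X$, and if the curve does not belong to $N$, then this point can be chosen outside $N$.
\item[(N3)] The marked points and the ends of the neck curves divide $\partial N\cap\partial\D$ into at most two arcs. Either $\partial N$ is connected, or it has two components. In the latter case there is at most one such arc, and its ends are joined by the outer curve of $N$.
\end{itemize}
For (N2) note that only the neck of a leaf can contain a marked point, and that both circles of $S'$ enclose all of $S'$. In (N3), two arcs occur when two circles cross $\partial\D$, or when $S'$ is a single marked point on $\partial\D$.

\step{Step 3: Blow-up at Lebesgue points and covering.}
We work in one frame and omit the index $S$. Let $\eps'\in(0,1)$, and put
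\[
  m(w,s):=\frac1{\eps's}\int_{B(w,(1+\eps')s)\setminus B(w,s)}\lambda.
\]
For almost every $w$ the blow-ups $\lambda(w+s\,\cdot)$ converge in $\mathrm L^2_{\mathrm{loc}}$ to the constant $\lambda(w)$ as $s\to0$. Then $m(w,s)/s\to2\pi(1+\eps'/2)\lambda(w)$, and so for all small $s$
\begin{equation}\label{eq:round}
  m(w,s)^2<\int_{B(w,s)}\bigl(4\pi(1+\eps')^2\lambda^2+\eps'\bigr).
\end{equation}
By the Vitali covering theorem there are finitely many disjoint discs $B(w_i,s_i)$ with $w_i\in K$, $s_i<1$ and $\cl{B(w_i,2s_i)}\subset\Omega\setminus P$, which satisfy~\eqref{eq:round} and for which the compact remainder $F:=K\setminus\bigcup_iB(w_i,s_i)$ has
\[
  \int_F\lambda^2<\eps'.
\]
By weak convergence, the mean of $\ell_j(\partial B(w_i,\rho))$ over $\rho\in[s_i,(1+\eps')s_i]$ tends to $m(w_i,s_i)$. For each $j$ we choose a radius $\rho$ in this interval for which $\ell_j$ is at most the mean. We call the resulting discs \emph{principal}. For large $j$ their closures lie in the rescaled disc $\D$.

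Next take $s<\delta^2/8$ so small that the integral of $\lambda^2$ over the $3s$-neighbourhood of $F$ is still less than $\eps'$. Consider the finitely many points $w\in s\Z^2$ for which $B(w,s)$ meets $F$. About each of them choose a disc with radius in $[s,2s]$, not tangent to the rescaled $\partial\D$, for which $\ell_j$ is at most its mean over this interval. We call these discs \emph{auxiliary}; they cover $F$. The mean converges to a limit that is at most
\[
  \frac1s\int_{B(w,2s)}\lambda\le\Bigl(4\pi\int_{B(w,2s)}\lambda^2\Bigr)^{1/2},
\]
and the discs $B(w,2s)$ have bounded overlap. So for large $j$ the squares of the lengths $\ell_j$ of the auxiliary circles add up to at most $C\eps'$.

We do this in every frame, with $\eps'$ sufficiently small in terms of $\eps,\delta,k$ and $L$. By~\eqref{eq:sum} and~\eqref{eq:round}, for large $j$,
\begin{equation}\label{eq:cover}
  \sum_{B\text{ principal}}\ell_j(\partial B)^2\le4\pi L+\eps,
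  \qquad
  \sum_{B\text{ auxiliary}}\ell_j(\partial B)^2\le\eps.
\end{equation}
The number of discs does not depend on $j$. The discs of the frame $S$ stay in a fixed compact subset of $\R^2\setminus P_S$, so for large $j$ their closures contain no marked point. Finally we discard, one at a time, every auxiliary disc whose intersection with $\D$ is empty or lies in another remaining auxiliary disc. By (N1), the closures of the sets $B\cap\D$ for the remaining discs, together with the closures of the necks, still cover $\cl\D$.

\step{Step 4: A partition with curved edges.}
Let $G_1$ be the plane graph formed by $\partial\D$, the neck curves, and the parts in $\cl\D$ of the principal and auxiliary circles. Its vertices are the intersection points, the marked points on $\partial\D$, and two further points on each circle contained in $\D$. It avoids $X$, and it has at most $n$ edges, with $n$ independent of $j$.

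Edges in $\partial\D$ are called \emph{boundary edges}, and the others \emph{interior edges}. An interior edge is given the weight $\int\lambda_j\,\mathrm ds$. A boundary edge with ends $a,b$ is given the weight $|p_j(a)-p_j(b)|$. Let $\A$ be the family of the cells $B\cap\D$, where $B$ is principal or auxiliary. We claim that
\begin{equation}\label{eq:A}
  \|\A\|^2\le4\pi L+C\eps.
\end{equation}

In view of~\eqref{eq:cover}, only the boundary edges of auxiliary discs $B$ need to be estimated. By (F), each vertex $v\in\cl B\cap\partial\D$ is the end of an auxiliary arc or a neck curve $\Sigma_v$ drawn in the same frame as $B$. There are at most $C$ such vertices.

The arc $\Sigma_v$ meets $\partial B\cap\cl\D$, for otherwise it would lie in $B$. This is impossible for a neck curve, which has diameter at least $\delta^2>4s$ in this frame. It is also impossible for the arc of an auxiliary disc $B'$. Indeed, the short arc $\partial\D\cap\cl{B'}$ would then have both ends in $B$ and so would lie in $B$. This would give $B'\cap\D\subset B$, and $B'$ would have been discarded.

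It follows that a boundary edge of $B\cap\D$ with ends $v,v'$ has weight at most
\[
  \ell_j(\Sigma_v)+\ell_j(\partial B)+\ell_j(\Sigma_{v'}).
\]
Each arc has two ends and therefore occurs as $\Sigma_v$ for at most $C$ discs $B$. Hence the auxiliary discs contribute at most $C(\eps+4k\sigma^2)\le C\eps$ to $\|\A\|^2$, which proves~\eqref{eq:A}.

Let $Z_1$ consist of $\partial\D$ and the neck curves, and let $W_1$ be the union of the necks. The members of $\A$ are convex and contain no marked point. By (N2), none of them contains a component of $Z_1$. Lemma~\ref{lem:uncross} yields a family $\A_1$ of cells without marked points such that
\begin{equation}\label{eq:A1}
  \|\A_1\|\le\|\A\|+2\eps.
\end{equation}
Let $H$ be the union of $Z_1$ and the boundaries of these cells. The bounded faces of $H$ are the members of $\A_1$ and the necks. We remove the vertices interior to the arcs in (N3), so that each of these arcs becomes a single boundary edge. No interior edge of $H$ ends at a removed vertex, and the cells of $\A_1$ are not affected.

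\step{Step 5: A partition with straight edges.}
We return to $Q$. The points of $Y\cap\partial Q$, which include the corners, are vertices of $H$. So the boundary edges of $H$ are segments of length at most $r$.

Let $\theta$ be given by Lemma~\ref{lem:straight} for $f,X,n,r$ and $\tau:=\eps/n$. Now fix $j$ so large that everything above holds and that $\|p_j-f\|_\infty<\min\{\theta,\tau/2\}$. Apply the lemma to $p_j$ and the interior edges of $H$. Adding the boundary edges of $H$ to the resulting graph, we obtain a rectilinear plane graph $G_2$, which we weight by $f$.

Every edge of $H$ now corresponds to a walk in $G_2$ whose weight exceeds that of the edge by at most $\tau$; a boundary edge corresponds to itself. In this way the boundary walk of $A\in\A_1$ becomes a closed walk $c_A$. The boundary of a neck $N$ becomes a system $c_N$ of one or two closed walks. The straightened neck curves have total weight at most $\eps+n\tau=2\eps$.

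Call a point \emph{odd} for a system of closed walks if their total winding number about it is odd. We record two facts.
\begin{itemize}
\item[(W1)] No point of $X$ is odd for any $c_A$. A point of $X$ is odd for $c_N$ only if it lies in $N$. A straightened closed neck curve has odd winding number about the points of $X$ that the original curve encloses.
\item[(W2)] Every point of $Q\setminus G_2$ is odd for at least one $c_A$ or $c_N$.
\end{itemize}
The first follows from Lemma~\ref{lem:straight}(ii). For the second, note that the boundary walks of the bounded faces of $H$ together use each interior edge twice and each boundary edge once. So the $c_A$ and $c_N$ add up to $\partial Q$ modulo~$2$.

For $A\in\A_1$, consider the faces of the connected graph traced by $c_A$ on which $c_A$ is odd. They are cells of $G_2$, and by (W1) they contain no point of $X$. An edge of this graph with an odd face on both sides is traversed at least twice by $c_A$. So the perimeters of these cells add up to at most $|c_A|_f$. If $\B$ is the family of all such cells, then by~\eqref{eq:A1}
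\[
  \|\B\|\le\|\A_1\|+2n\tau\le\|\A\|+4\eps.
\]

Let $Z_2$ consist of $\partial Q$ and the straightened neck curves, so that $|Z_2|\le2\eps$. Call a face of $Z_2$ \emph{thin} if it is odd for some $c_N$, and let $W_2$ be the union of the thin faces. By (W2), the closures of the members of $\B$ cover $Q\setminus\cl{W_2}$. A component of $Z_2$ that does not contain $\partial Q$ consists of straightened closed neck curves. By (N2) and (W1) it winds about a point of $X$, and so it cannot lie in a member of $\B$.

A second application of Lemma~\ref{lem:uncross} therefore gives a family $\B_1$ of cells without points of $X$ such that
\begin{equation}\label{eq:B1}
  \|\B_1\|\le\|\A\|+8\eps.
\end{equation}
Let $\Gamma\subset G_2$ be the union of $Z_2$ and the boundaries of these cells. The bounded faces of $\Gamma$ are the members of $\B_1$ and the thin faces.

\step{Step 6: The triangulation.}
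By (W1) and (N2), no face of $\Gamma$ contains two points of $X$. An open disc of radius $2r$ in $Q$ contains at least two such points, so every point of $Q$ is within distance $2r$ of $\Gamma$. Theorem~\ref{thm:graph} yields a triangulation $\T$ with $\mesh\T\le\sqrt{17}\,r\le5r$ and
\begin{equation}\label{eq:thick}
  \sum_{A\in\B_1}\Area(I_\T f|_A)\le\frac{\|\B_1\|^2}{4\pi}.
\end{equation}

It remains to estimate the area over a thin face $T$. Choose a neck $N$ such that $T$ is odd for $c_N$. The winding numbers of $c_N$ vanish outside $Q$. So every boundary edge adjacent to $T$ belongs to $c_N$, that is, it is one of the arcs in (N3). Let $T'\supset T$ be the corresponding face of the graph traced by $c_N$. It lies in $\inte Q$, and by (W1) every point of $X\cap T'$ lies in $N$.

We claim that every hole $E$ of $T$ contains a hole of $T'$. Otherwise $E\subset T'$. Now $E$ contains a component of $Z_2$, and this component, lying in $T'$, consists of straightened closed neck curves that do not belong to $N$. By (N2) and (W1), such a curve has odd winding number about a point $x\in X\setminus N$. The complement of $E$ is connected and unbounded, so $x\in E\subset T'$. This contradiction proves the claim.

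In view of (N3), only two cases can occur.
\begin{itemize}
\item[(a)] The face $T$ has no hole and is adjacent to at most two boundary edges. We apply~\eqref{eq:thin} to $T$, omitting these edges.
\item[(b)] The face $T$ has one hole and is adjacent to at most one boundary edge. The weight of this edge is at most that of the straightened outer curve of $N$, which joins its ends. Since the edge graph of $\T$ is connected, some edge of $\T$ inside $T$ joins the two components of $\partial T$. Removing it from $T$ leaves a cell. We apply~\eqref{eq:thin} to this cell, omitting the two passages along the removed edge.
\end{itemize}
In both cases $\Area(I_\T f|_T)\le s_T(s_T+2D)$, where $s_T$ is the weight of the steps that were not omitted.

An edge of $Z_2$ outside $\partial Q$ is counted at most twice in $\sum_Ts_T$. A boundary edge from case (b) is adjacent to only one face, and these edges have total weight at most $2\eps$. Hence $\sum_Ts_T\le6\eps$, and
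\[
  \sum_{T\text{ thin}}\Area(I_\T f|_T)\le6\eps(6\eps+2D).
\]
Together with~\eqref{eq:A},~\eqref{eq:B1} and~\eqref{eq:thick}, this is~\eqref{eq:goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} H.~Boedihardjo and X.~Geng, \emph{Simple piecewise geodesic interpolation of simple and Jordan curves with applications}, Constr. Approx. \textbf{42} (2015), 161--180.

\bibitem{Ces} L.~Cesari, \emph{Surface Area}, Annals of Mathematics Studies 35, Princeton University Press, 1956.

\bibitem{Hus} H.~D. Huskey, \emph{Contributions to the problem of Ge\"ocze}, Duke Math. J. \textbf{11} (1944), 249--257.

\bibitem{KR} J.~Kristensen and F.~Rindler, \emph{Piecewise affine approximations for functions of bounded variation}, Numer. Math. \textbf{132} (2016), 329--346; arXiv:1211.1792.

\bibitem{Leb} H.~Lebesgue, \emph{Int\'egrale, longueur, aire}, Ann. Mat. Pura Appl. (3) \textbf{7} (1902), 231--359.

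\bibitem{LL} D.~T. Lee and A.~K. Lin, \emph{Generalized Delaunay triangulation for planar graphs}, Discrete Comput. Geom. \textbf{1} (1986), 201--217.

\bibitem{Mam} A.~Mambriani, \emph{Sul problema di Ge\"ocze}, Ann. Scuola Norm. Sup. Pisa (2) \textbf{13} (1944), 1--17.

\bibitem{MT} B.~Mohar and C.~Thomassen, \emph{Graphs on Surfaces}, Johns Hopkins University Press, 2001.

\bibitem{Mor} C.~B. Morrey, Jr., \emph{An analytic characterization of surfaces of finite Lebesgue area. Part I}, Amer. J. Math. \textbf{57} (1935), 692--702.

\bibitem{Mul} H.~P. Mulholland, \emph{Solution of Ge\"ocze's problem for a continuous surface $z=f(x,y)$}, Proc. London Math. Soc. (2) \textbf{51} (1950), 285--293.

\bibitem{NR} D.~Ntalampekos and M.~Romney, \emph{Polyhedral approximation of metric surfaces and applications to uniformization}, Duke Math. J. \textbf{172} (2023), 1673--1734.

\bibitem{Oss} R.~Osserman, \emph{The isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{84} (1978), 1182--1238.

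\bibitem{Par} T.~H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. \textbf{44} (1996), 595--633.

\bibitem{Pom} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Rado43} T.~Rad\'o, \emph{On a problem of Ge\"ocze}, Amer. J. Math. \textbf{65} (1943), 361--381.

\bibitem{Rado48} T.~Rad\'o, \emph{Length and Area}, AMS Colloquium Publications 30, 1948.

\bibitem{ST} Z.~Svitkina and \'E.~Tardos, \emph{Min-max multiway cut}, APPROX--RANDOM 2004, Lecture Notes in Comput. Sci. 3122, Springer, 2004, 207--218.

\bibitem{VS} J.~Van Schaftingen, \emph{Approximation in Sobolev spaces by piecewise affine interpolation}, J. Math. Anal. Appl. \textbf{420} (2014), 40--47.

\end{thebibliography}

\end{document}
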